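\documentclass[reqno,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{athm}{Theorem}
\renewcommand{\theathm}{\Alph{athm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\Orth}{\mathrm{O}}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Int}{int}

\begin{document}
\title{\LARGE\bfseries Ordered handle decompositions in families}
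\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
{\renewcommand{\thefootnote}{}
\footnotetext{2020 \textit{Mathematics Subject Classification}: Primary: 57R65, 57R45; Secondary: 55R40, 57K20, 57K40, 57R52.}
\footnotetext{\textit{Key words and phrases}: handlebodies, parametrised Morse theory, framed functions, moduli spaces of manifolds.}}

\begin{abstract}
We prove Smale's rearrangement theorem for families with any number of parameters. On a compact manifold of dimension $n\ge3$, the space of generalised Morse functions is weakly equivalent to the subspace of those in which, for each $1\le i\le n-2$, the handles of index at most $i$ precede all the others. The classical argument by general position stops at one parameter. Our main step shows that the space of ordered handle decompositions is independent of low-dimensional markings of the boundary. As an application, we prove that the space of ordered framed functions is contractible. Every smooth manifold bundle is therefore fibrewise a union of handlebodies, up to stabilisation along walls in the base. In dimensions $3$ and $4$, this provides Heegaard splittings and Kirby diagrams in arbitrary families.
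\end{abstract}

\section{Introduction}

Moduli spaces of handlebodies are unusually well understood. In dimension $3$, their homology becomes independent of the genus and of the number of marked boundary discs, by work of Hatcher and Wahl \cite{HW10}. Randal-Williams and Wahl \cite{RWW} treated twisted coefficients, and Lindell and Souli\'e \cite{LS} extended the twisted results to general boundary markings and to moduli spaces with tangential structures. In high dimensions, stability is due to Perlmutter \cite{Per}, and the stable homology was computed by Botvinnik and Perlmutter \cite{BP}. Much of the interest of handlebodies comes from the fact that every manifold is glued from them: by Smale's rearrangement theorem \cite{Sma}, its handles can be attached in order of increasing index. To relate moduli spaces of handlebodies to those of arbitrary manifolds, one needs this fact in families. In this paper we prove it, for any number of parameters.

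\paragraph*{Ordered functions.}
Let $W$ be a compact manifold of dimension $n\ge3$, with boundary $\partial_-W\sqcup\partial_+W$, where either part may be empty. A \emph{generalised Morse function} is a function all of whose critical points are nondegenerate or of \emph{birth--death} type. The latter means that in suitable coordinates
\begin{equation}\label{eq:bd}
f=f(0)+z^3-|x|^2+|w|^2,\qquad (x,w,z)\in\bR^{j}\times\bR^{n-1-j}\times\bR .
\end{equation}
We give such a point the index $j+\half$. We write $\cG(W)$ for the space of generalised Morse functions $f\colon W\to[-1,n+1]$ which agree with a fixed submersion near $\partial W$ and satisfy $f^{-1}(-1)=\partial_-W$ and $f^{-1}(n+1)=\partial_+W$. We call $f$ \emph{ordered} if
\begin{equation}\label{eq:ordered}
\operatorname{sign}\bigl(f(a)-i-\half\bigr)=\operatorname{sign}\bigl(\ind(a)-i-\half\bigr)
\end{equation}
for every critical point $a$ and every integer $1\le i\le n-2$. These functions form a subspace $\cG^{\ord}(W)$. If $f$ is ordered and Morse, the level $i+\half$ cuts $W$ into two relative handlebodies, with handles of index at most $i$ on one side and at most $n-1-i$ on the other.

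\paragraph*{Rearrangement in families.}
A gradient orbit running up from a critical point of index $j$ to one of index $i<j$ occurs in codimension $j-i+1\ge2$. This is why single functions and paths of functions can be ordered \cite{Sma,Cer}. With two parameters such orbits do occur, and they cannot be perturbed away. They are the $i/(i+1)$ intersections of Hatcher and Wagoner \cite{HW73}, and in dimension $3$ they give rise to the handleswaps of Juh\'asz, Thurston and Zemke \cite{JTZ}. The $h$-principles of Igusa \cite{Igu84} and of Eliashberg and Mishachev \cite{EM00} determine the homotopy type of $\cG(W)$, but do not control the order of the critical points. To our knowledge, no general rearrangement theorem was known beyond one parameter.

\begin{athm}[Theorem~\ref{thm:order}]\label{thmA}
For every compact manifold $W$ of dimension $n\ge3$, the inclusion $\cG^{\ord}(W)\hookrightarrow\cG(W)$ is a weak homotopy equivalence. The same holds if all indices are required to lie in a given interval $[p,q]$, for integers $p<q$.
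\end{athm}

\begin{rmk}
The proof creates new cancelling pairs of handles, and this cannot be avoided. Take two cancelling pairs of indices $(i,i+1)$, and circle a parameter at which an orbit runs from the $(i+1)$-handle of one pair up to the $i$-handle of the other. This gives a loop of ordered Morse functions which is null-homotopic among Morse functions. It is not null-homotopic among ordered Morse functions, since it acts on the $i$-th homology of $\{f\le i+\half\}$ by an elementary matrix. We give no bound on the number of new pairs. Note also that \eqref{eq:ordered} does not separate index $0$ from index $1$, nor index $n-1$ from index $n$, and our method does not do so.
\end{rmk}

\paragraph*{Independence of boundary markings.}
The main step concerns gradient flows. We call a flow \emph{ordered} if none of its orbits obstructs \eqref{eq:ordered}; see Definition~\ref{def:flow}.

\begin{athm}[Theorem~\ref{thm:marking}]\label{thmB}
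Let $1\le i\le n-2$, and let $C\subset\partial_+W$ be a closed submanifold of dimension less than $i$. The ordered flows in which no orbit runs from a critical point of index greater than $i$ to $C$ form a weakly equivalent subspace of the space of all ordered flows.
\end{athm}

For $n=3$, the set $C$ consists of marked points, each joined by an orbit to the lower side of a Heegaard splitting. Theorem~\ref{thmB} is then a homotopical counterpart of the independence of marked discs in \cite{HW10,LS}. Our basic operation attaches a handle joining two marked discs, like the second stabilisation map in those papers. The resolution by parallel copies of a cell follows a pattern familiar from the work of Galatius and Randal-Williams \cite{GRW}. An algebraic prototype is Suslin's theorem that Volodin's space is acyclic \cite{Sus}, which also gains room by adding basis vectors.

\paragraph*{Moduli spaces with tangential structures.}
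The space of \emph{framed} functions, introduced by Igusa \cite{Igu87}, is contractible by a theorem of Eliashberg and Mishachev \cite{EM12}; see also Kupers \cite{Kup}, who credits an unpublished proof to Galatius. We strengthen this theorem as follows.

\begin{athm}[Theorem~\ref{thm:framed} and Corollary~\ref{cor:moduli}]\label{thmC}
The space of ordered framed functions on $W$ is weakly contractible. Hence every smooth $W$-bundle admits a fibrewise ordered framed function, unique up to contractible choice. For every tangential structure $\theta$, the moduli space of ordered framed functions on $\theta$-manifolds diffeomorphic to $W$ is weakly equivalent to $\B\Diff^\theta(W)$.
\end{athm}

\paragraph*{Applications.}
For $n=3$, every bundle of closed orientable $3$-manifolds carries a family of Heegaard splittings, which degenerates only by stabilisations. Theorem~\ref{thmA} also shows that a handleswap loop is null-homotopic through Heegaard splittings once further handles are allowed. For $n=4$, every bundle carries a family of decompositions into a $1$-handlebody, a layer of $2$-handles and a second $1$-handlebody. This is a family of Kirby diagrams, and with framings these families model the whole homotopy type of $\B\Diff(W)$. Finally, the case $q=p+1$ of Theorem~\ref{thmA} shows that the families produced by Igusa's two-index theorem \cite{Igu88} may be taken to be ordered.

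\paragraph*{Conventions and notation.}
Manifolds are smooth and function spaces carry the $C^\infty$ topology. Families are parametrised by finite complexes unless stated otherwise. Diffeomorphisms fix a neighbourhood of the boundary, and bundles are trivialised there. Every map is $(-1)$-connected.

\tableofcontents

\section{Background}\label{s:background}

In \S\ref{ss:gmf} we recall the facts we need about gradient flows. In \S\ref{ss:flows} we compare ordered flows with ordered functions, and in \S\ref{ss:tools} we state two homotopical lemmas.

\subsection{Recollections on generalised Morse functions}\label{ss:gmf}

A \emph{flow} on $W$ is a pair $(f,g)$ of a function $f\in\cG(W)$ and a Riemannian metric $g$, which is fixed near $\partial W$. Its \emph{orbits} are the nonconstant maximal integral curves of $\nabla_gf$, oriented by increasing $f$. The following facts are standard; see \cite{Cer,HW73}.

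\begin{itemize}
\item[(G1)] Being a generalised Morse function is an open condition. Near a nondegenerate critical point, a nearby function has exactly one critical point, of the same index. Near a birth--death point of index $j+\half$, it has no critical point, or one birth--death point of the same index, or two nondegenerate points of indices $j$ and $j+1$, of which the first has the smaller value.
\item[(G2)] An orbit starts at a critical point or on $\partial_-W$, and ends at a critical point or on $\partial_+W$. A critical point together with the orbits starting (resp.\ ending) at it forms its \emph{ascending} (resp.\ \emph{descending}) set. For index $j$, these are submanifolds of dimensions $n-j$ and $j$. For index $j+\half$, they are half-spaces of dimensions $n-j$ and $j+1$, and the latter meets a level just below in a smooth closed $j$-disc.
\item[(G3)] Given a convergent sequence of flows and a segment of an orbit of each, a subsequence of these segments converges to a possibly constant \emph{broken orbit} of the limit flow, that is, a chain of orbit segments joined at critical points.
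\end{itemize}

\subsection{Ordered flows}\label{ss:flows}

\begin{defn}\label{def:flow}
An orbit from a critical point $a$ to a critical point $b$ is \emph{retrograde} if $\ind(a)>i$ and $\ind(b)<i+1$ for some integer $1\le i\le n-2$. A flow is \emph{ordered} if it has no retrograde orbit. A set of regular points is \emph{$i$-free} if no orbit through it starts at a critical point of index greater than $i$.
\end{defn}

An ordered function gives an ordered flow for every metric. In an ordered flow, if a broken orbit passes a critical point of index greater than $i$, then all its later critical points have index at least $i+1$.

\begin{lem}\label{lem:open}
A limit of retrograde orbits contains a retrograde orbit. In particular, being ordered is an open condition. Among ordered flows, being $i$-free is an open condition on the pair consisting of a flow and a regular point.
\end{lem}
\begin{proof}
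We may assume that the same $i$ serves for all the orbits in the sequence. By (G1), the limit runs from a point $a$ with $\ind(a)>i$ to a point $b$ with $\ind(b)<i+1$. If it were constant, the orbits would join the two critical points near a birth--death point, starting from the one with the larger value, which is absurd. So there is a first critical point after $a$ whose index is less than $i+1$, and the orbit ending there is retrograde. The last statement follows from (G1), (G3) and the observation preceding the lemma.
\end{proof}

\begin{lem}\label{lem:values}
Let $(f_k,g_k)_{k\in K}$ be a family of ordered flows. There is a family of ordered functions $f'_k$ which have positive derivative along the orbits, such that $f'_k-f_k$ is locally constant near the critical set and zero near $\partial W$. The straight path from $f_k$ to $f'_k$ lies in $\cG(W)$, and it lies in $\cG^{\ord}(W)$ if $f_k$ does.
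\end{lem}
\begin{proof}
All the conditions on $f'_k$ are convex. This proves the last statement, and shows that it suffices to construct $f'_k$ near a given parameter $k_0$.

Sort the critical points of $f_{k_0}$ into classes according to the position of their index relative to the numbers $i+\half$, for $1\le i\le n-2$. No orbit runs from a class to a lower one, and none joins two points of index $i+\half$. So we can assign new critical values which satisfy \eqref{eq:ordered} and increase along orbits. The proof of \cite[Th.~4.1]{Mil} changes the relative height of critical points that are not joined by an orbit, and does not use their nondegeneracy. Applying it repeatedly gives a function $u$, locally constant near the critical set and zero near $\partial W$, such that $f_{k_0}+u$ has the assigned values and positive derivative along orbits.

For $k$ near $k_0$, the function $f_k+u$ still has positive derivative along orbits. Condition \eqref{eq:ordered} can only fail near a birth--death point $b$ of $f_{k_0}$. On the closed set of parameters for which there are critical points near $b$, the mean of their values is a continuous function of $k$. Extend it continuously to all $k$ near $k_0$, and correct $f_k+u$ by a small multiple of a bump function equal to $1$ near $b$, so that this mean becomes constant. By (G1), the result is ordered.
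\end{proof}

\subsection{Homotopical tools}\label{ss:tools}

\begin{lem}[{Weiss \cite[Lem.~2.2]{Wei}}]\label{lem:weiss}
A Serre microfibration with weakly contractible fibres is a Serre fibration. In particular, let $K$ be a finite complex and $E$ an open subset of a product $K\times P$. If $E\to K$ has weakly contractible fibres, then every section over a subcomplex extends over $K$.
\end{lem}

\begin{lem}\label{lem:nerve}
Let $\{U_t\}$ be an open cover of a space $Y$, and put $U_T=\bigcap_{t\in T}U_t$ for finite nonempty $T$. If all inclusions $U_{T'}\subset U_T$ with $T\subset T'$ are weak equivalences, then so is each inclusion $U_t\subset Y$.
\end{lem}
\begin{proof}
The space $Y$ is weakly equivalent to the homotopy colimit of the $U_T$ \cite{DI}. This is a diagram of weak equivalences indexed by a contractible poset.
\end{proof}

\section{Independence of boundary markings}\label{s:marking}

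In this section we prove Theorem~\ref{thmB}, in the more general form needed in \S\ref{s:order}. After some preliminaries on collars in \S\ref{ss:collars}, we construct a cancelling pair of handles in \S\ref{ss:plug}. The key induction is in \S\ref{ss:key}, and the proof is completed in \S\ref{ss:proofB}.

Let $N$ be either $W$ or a regular sublevel set $\{h\le c\}$ of a flow on $W$. In the second case $\partial_+N=\{h=c\}$. We consider flows on $N$ which agree with the given one near $\partial N$, with interior values in $(-1,n+1)$. A \emph{marking} is a tuple $F=(F_1,\dots,F_{n-2})$ of compact subsets of $\partial_+N$. We write $Y(F)$ for the space of ordered flows on $N$ for which each $F_l$ is $l$-free. We write $F+_iC$ for the marking obtained by replacing $F_i$ with $F_i\cup C$.

\begin{thm}\label{thm:marking}
Let $F$ be a marking and $1\le i\le n-2$. Let $C\subset\partial_+N$ be a compact set such that $C\setminus F_i$ is a submanifold of dimension less than $i$. Then the inclusion $Y(F+_iC)\hookrightarrow Y(F)$ is a weak equivalence. If $i\ge p$, the same holds for flows with indices in $[p,q]$.
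\end{thm}

\subsection{Collars and isotopies}\label{ss:collars}

The given flow defines a collar $\partial_+N\times[-1,0]$ with vertical orbits. A flow is \emph{standard} on a subset of this collar if it agrees there with the given one. By stretching the collar and reparametrising the values of the function, we can deform any family of flows until it is standard on the whole collar. This does not change which critical points and boundary points are joined by orbits, and it preserves standardness on sets of the form $U\times[-1,0]$. Hence requiring standardness on such a set does not change the weak homotopy type of $Y(F)$. In the same way, we may attach a new collar carrying a flow of its own, and regard the result as a flow on $N$.

By changing only the metric, we may \emph{tilt} the flow in a collar by an isotopy $\phi_s$ of the level set. This gives a path of flows in which the orbit ending at $(a,0)$ starts at $(\phi_s(a),-1)$.

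\begin{lem}\label{lem:isotopy}
Let $F\subset F'$ be markings. Suppose that for all neighbourhoods $U_l$ of the $F_l$ there is an isotopy $\phi_s$ of $\partial_+N$, starting at the identity, such that
\[
\phi_s(F_l)\subset F_l,\qquad \phi_s(F'_l)\subset F'_l,\qquad \phi_1(F'_l)\subset U_l
\]
for all $s$ and $l$. Then $Y(F')\hookrightarrow Y(F)$ is a weak equivalence.
\end{lem}
\begin{proof}
Given a family in $Y(F)$, Lemma~\ref{lem:open} provides neighbourhoods $U_l$ which are $l$-free for all its members. Attaching a collar tilted by $\phi_s$ deforms the family into $Y(F')$, and members of $Y(F')$ stay in $Y(F')$.
\end{proof}

For the rest of \S\ref{s:marking}, we fix $i$ and put $m=n-1-i$, so that $m\ge1$. Until \S\ref{ss:proofB}, we also fix nested compact sets $F_l$ for $l\ne i$, with the conventions $F_0=\emptyset$ and $F_{n-1}=\partial_+N$. We call a compact set $G$ \emph{admissible} if $F_{i-1}\subset\Int G$ and $G\subset\Int F_{i+1}$. We write $Y(G)$ for the space associated to the marking with $F_i=G$, and say \emph{free} for $i$-free. Isotopies supported in $\Int F_{i+1}\setminus F_{i-1}$ preserve all the other $F_l$. So by Lemma~\ref{lem:isotopy}, passing to a regular neighbourhood of $G$ does not change the weak homotopy type of $Y(G)$.

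\subsection{A cancelling pair of handles}\label{ss:plug}

Let $Q=D^i\times D^m\times[-1,0]$, with coordinates $(x,w,z)$, and let $A=\{|x|\ge\half\}\subset D^i\times D^m$.

\begin{lem}\label{lem:plug}
There is a path of flows $\Pi_\lambda$ on $Q$, for $\lambda\in[0,1]$, starting at the vertical flow and vertical near $\partial Q$, with the following properties.
\begin{enumerate}
\item[(i)] The critical set of $\Pi_\lambda$ is empty, or a birth--death point of index $i+\half$, or a pair of points $a,b$ of indices $i,i+1$ with $a$ lower than $b$. For $\lambda=1$ it is such a pair.
\item[(ii)] Every orbit of $\Pi_\lambda$ ending in $A\times\{0\}$ starts in $A\times\{-1\}$.
\item[(iii)] Every orbit of $\Pi_1$ ending at $a$ starts in $A\times\{-1\}$. Every orbit of $\Pi_1$ ending in the disc $\{w=0,\ z=0\}$ starts at $a$ or in $A\times\{-1\}$.
\end{enumerate}
\end{lem}
\begin{proof}
We use the standard creation of a cancelling pair \cite[Lem.~8.2]{Mil}. It modifies the function $z$ in a compact set and is invariant under $\Orth(i)\times\Orth(m)$. Its critical points lie on the $z$-axis, where the Hessian is negative in $x$ and positive in $w$. We scale it so that it is supported in $\{|x|<\frac14,\ z>-\half\}$, and take the metric to be Euclidean there.

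Consider the flow after the pair has been created. By symmetry, the subspace $\{w=0\}$ is invariant. It contains the descending set of $a$, and $b$ is a local maximum in it. The orbits ending at $a$ therefore cross the plane $z=-\half$ in a sphere $\{|x|=r_0,\ w=0\}$. Together with the disc bounded by this sphere, they enclose a region of $\{w=0\}$ which no orbit leaves in forward time. So an orbit ending in $\{w=0,\ z=0\}$ either starts at $a$, or crosses $z=-\half$ at a point with $|x|>r_0$.

Now tilt the flow in $\{z<-\half\}$ by a compactly supported isotopy which preserves $w$, moves points radially outwards in $x$, and takes radius $r_0$ to radius $\frac34$ when $w=0$. The path $\Pi_\lambda$ first performs this tilt and then creates the pair.
\end{proof}

Let $G$ be an admissible submanifold of codimension $0$. Let
\[
H=D^i\times D^m\subset\Int F_{i+1}\setminus F_{i-1}
\]
be an $i$-handle attached to it, thickened so that $H\cap G=A$. Put $Y=Y(G)$ and $Y'=Y(G\cup H)$.

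For a round ball $B\subset\Int D^m$, we identify the box $V=D^i\times B\times[-1,0]$ in the collar with $Q$. If $y\in Y$ is standard on $V$, we write $y\cdot\Pi_{B,\lambda}$ for the flow obtained by inserting $\Pi_\lambda$ in $V$, and we call the inserted flow a \emph{plug}. We have two properties.
\begin{itemize}
\item[(P1)] The flow $y\cdot\Pi_{B,1}$ lies in $Y$, and the disc $D^i\times\{t\}$ is free for it, where $t$ is the centre of $B$.
\item[(P2)] If $D^i\times B$ is free for $y$, then $y\cdot\Pi_{B,\lambda}$ lies in $Y$ for all $\lambda$.
\end{itemize}
Indeed, orbits entering $V$ stay in it, so a new retrograde orbit would have to end in $V$. In (P1), the orbits ending at $a$ come through $A\subset G$, which is free. The orbits ending at $b$ come from $a$ or through $H\subset F_{i+1}$. In (P2), every orbit entering $V$ is free. So the flows are ordered in both cases. The set $G$ stays free by Lemma~\ref{lem:plug}(ii). The sets $F_l$ with $l<i$ miss $V$. Those with $l>i$ stay $l$-free, because they contain $H$ and the new critical points have index at most $i+1$. The statement about $D^i\times\{t\}$ is Lemma~\ref{lem:plug}(iii). Plugs in disjoint boxes can be inserted independently.

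\subsection{Marking a handle of index $i$}\label{ss:key}

We keep the notation of \S\ref{ss:plug}. The first lemma allows us to apply (P2) locally in a family.

\begin{lem}\label{lem:thin}
Every map from a sphere $K$ to $Y$ is homotopic to one such that, for each $k\in K$, the disc $D^i\times\{t\}$ is free for some $t\in\Int D^m$.
\end{lem}
\begin{proof}
Let $\Theta_k\subset\partial_+N$ be the set of ends of orbits starting at critical points of index at least $i+1$. By (G2), it is a finite union of submanifolds of dimension less than $m$, so $\Theta_k\cap H$ projects to a null set in $D^m$. It is compact by (G3), since the flow is ordered. All other points that are not free come from birth--death points of index $i+\half$. Their ascending sets have one dimension too many, and we shrink them.

Make the family smooth and generic, so that these birth--death points form a closed submanifold $\Lambda\subset K\times N$. Near each $(k,b)\in\Lambda$, the function $f_k$ has the form \eqref{eq:bd}, in coordinates which depend smoothly on $(k,b)$ up to $\Orth(i)\times\Orth(m)$; see \cite{Igu84}. For small $r$, and $\delta$ small compared with $r^2$, put
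\[
L_{k,b}=\{z^3-|x|^2+|w|^2=\delta,\ |x|<r,\ |w|<r\}.
\]
The ascending set of $b$ meets the level $f_k(b)+\delta$ in a compact subset of $L_{k,b}$. Adding $\mu z$ to the defining function, for $\mu\ge0$, deforms $L_{k,b}$ equivariantly to a smooth graph over the coordinates $(x,w)$. So the $L_{k,b}$ are the fibres of a Euclidean vector bundle over $\Lambda$. Given $\eta>0$, choose a compactly supported fibrewise isotopy which contracts the compact subsets above into the balls of radius $\eta$. Realise it by tilting the flow just below each $L_{k,b}$, and damp out this modification over nearby parameters.

We check that this deformation stays in $Y$ if $r$ and the set of nearby parameters are small enough. By (G3), an orbit passing close to $b$ is close to a broken orbit through $b$. As the flow is ordered and $G$ is free, an orbit through one of the tilted regions has the following properties. It starts on $\partial_-N$ or at a critical point of index at most $i+1$. It ends at a critical point of index at least $i+1$ or in $\partial_+N\setminus G$. It meets no other tilted region. However we reconnect the two halves of these orbits, we create no retrograde orbit and violate no marking.

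After the deformation, the ascending set of $b$ leaves $L_{k,b}$ through the ball of radius $\eta$, and then follows the original flow. By (G3), as $\eta\to0$, its intersection with $\partial_+N$ enters any neighbourhood of the union of the original $\Theta_k$ and at most one further point. So the measure of its projection from $H$ to $D^m$ tends to $0$, uniformly on the compact set $\Lambda$. The number of birth--death points of a member of the family is bounded, and the new $\Theta_k$ again projects to a null set. For small $\eta$, the points of $H$ that are not free therefore do not project onto $\Int D^m$.
\end{proof}

\begin{prop}\label{prop:key}
Suppose that there is an admissible set $G_0\subset G$ such that $Y'\hookrightarrow Y(G_0)$ is a weak equivalence. Then $\iota\colon Y'\hookrightarrow Y$ is a weak equivalence.
\end{prop}
\begin{proof}
We assume that $\iota$ is $d$-connected, for some $d\ge-1$, and prove that it is $(d+1)$-connected. Let $\rho\colon Y\hookrightarrow Y(G_0)$ be the inclusion. As $\rho\iota$ is a weak equivalence, $\iota$ is injective on components and on all homotopy groups. We claim that it suffices to prove:
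\begin{equation}\label{eq:free}
\text{every map }K=S^{d+1}\to Y\text{ is freely homotopic to a map into }Y'.
\end{equation}
This is clear for $d=-1$. For $d\ge0$, the group $\pi_{d+1}(Y)$ is generated by the image of $\iota_*$ and the kernel of $\rho_*$. If an element of this kernel is freely homotopic to $\iota\beta$, then $\rho\iota\beta$ is null-homotopic, hence so is $\beta$, and the element is trivial. This proves the claim. We now establish \eqref{eq:free} in three steps.

\smallskip\noindent\emph{Step 1: inserting plugs.}
Let $k\mapsto y_k$ be the given family. We may assume that it is as in Lemma~\ref{lem:thin} and standard on the collar. Triangulate $K$ finely, and let $T$ be the set of its $(d+1)$-simplices. By Lemma~\ref{lem:open}, there are pairwise disjoint balls $B_\tau\subset\Int D^m$, for $\tau\in T$, such that $D^i\times B_\tau$ is free over a neighbourhood of $\tau$. Write $V_\tau$ for the corresponding boxes. For $\lambda\in[0,1]^T$, write $y\cdot\Pi_\lambda$ for the result of inserting $\Pi_{\lambda_\tau}$ in each $V_\tau$.

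Choose functions $\lambda_\tau\colon K\to[0,1]$, equal to $1$ on $\tau$ and supported in the above neighbourhoods. By (P2), our family is homotopic in $Y$ to
\[
\Psi(k)=y_k\cdot\Pi_{\lambda(k)} .
\]

\smallskip\noindent\emph{Step 2: compressing the $d$-skeleton.}
Let $Y''\subset Y'$ be the weakly equivalent subspace of flows that are standard on $H\times[-1,0]$. For $I\subset T$, we define two subspaces of $Y$:
\begin{itemize}
\item $Z_I$ consists of the flows obtained by inserting $\Pi_1$ in each $V_\tau$ with $\tau\in I$, starting from a member of $Y$ which is standard on these boxes;
\item $Z''_I$ consists of the flows $y\cdot\Pi_\mu$, where $y\in Y''$ and $\mu_\tau=1$ for all $\tau\in I$.
\end{itemize}
We may take $\lambda\mapsto\Pi_\lambda$ to be injective, so that $Z''_I\cong Y''\times[0,1]^{T\setminus I}$. By (P1) and (P2), we have $Z''_I\subset Z_I$, and both spaces grow as $I$ shrinks. Deleting the plugs indexed by $I$ identifies the inclusion $Z''_I\subset Z_I$ with $\iota$, up to weak equivalence. So it is $d$-connected.

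For a simplex $\sigma$ of $K$, let $I(\sigma)$ be the set of $\tau\in T$ containing $\sigma$. Then $\Psi(\sigma)\subset Z_{I(\sigma)}$. We deform $\Psi$, preserving these containments, until $\Psi(\sigma)\subset Z''_{I(\sigma)}$ for all $\sigma$ of dimension at most $d$. This is done by induction on $\dim\sigma$. The boundary of $\sigma$ already maps to $Z''_{I(\sigma)}$, so by $d$-connectivity we can compress $\sigma$ into $Z''_{I(\sigma)}$, inside $Z_{I(\sigma)}$ and relative to its boundary. We then extend the homotopy over each larger simplex $\sigma'$ inside $Z_{I(\sigma')}$.

\smallskip\noindent\emph{Step 3: moving the plugs to one position.}
On the $d$-skeleton we now have $\Psi=y\cdot\Pi_\mu$, where $y$ takes values in $Y''$ and $\mu_\tau=1$ on $\partial\tau$. On each $\tau\in T$, the box $V_\tau$ contains $\Pi_1$. Deform $\mu$ to $0$ over the $d$-skeleton. To extend this deformation over $\tau$, insert a collar of $\partial\tau$, along which $\mu$ returns from $0$ to its former value by raising first $\mu_\tau$ and then the other coordinates. This is possible since the cube $[0,1]^T$ is contractible.

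We now regard all plugs other than the one in $V_\tau$ as part of the underlying flow over $\tau$. The family then has the form
\[
\Psi(k)=y'_k\cdot\Pi_{B_\tau,\nu(k)}\qquad(k\in\tau),
\]
for continuous maps $y'\colon K\to Y$ and $\nu\colon K\to[0,1]$. Here $y'$ is standard on $V_\tau$ over $\tau$, the function $\nu$ vanishes on the $d$-skeleton, and $y'_k\in Y''$ whenever $\nu(k)<1$.

Attach a new collar and slide the remaining plug vertically into it. In this collar, move each $B_\tau$ through round balls to one fixed ball $B$ centred at $0$. This stays in $Y$, by (P1) where $\nu=1$ and by (P2) where $\nu<1$. The movements for different $\tau$ are compatible, since $\nu=0$ on the $d$-skeleton. Finally, use (P2) to raise $\nu$ to $1$ everywhere. By (P1), the disc $D^i\times\{0\}$ is now free for all members of the family. Lemma~\ref{lem:isotopy} then deforms the family into $Y'$, which proves \eqref{eq:free}.
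\end{proof}

\subsection{Proof of Theorem~\ref{thm:marking}}\label{ss:proofB}

Replacing each $F_l$ by $F_1\cup\dots\cup F_l$ does not change $Y(F)$, so we may assume that the $F_l$ are nested. An $i$-free set is $l$-free for all $l\ge i$. We may therefore add $C$ to $F_{n-2},F_{n-3},\dots,F_i$ in turn, which reduces the theorem to the case $C\subset F_{i+1}$.

By Lemma~\ref{lem:open}, the space $Y(F)$ is the increasing union of the open sets $Y(F')$, where $F'$ runs through shrinking neighbourhoods of $F$. Likewise, $Y(F+_iC)$ is the union of the $Y(F'+_iC)$. So we may assume that $F_i$ is an admissible submanifold of codimension $0$ whose boundary is transverse to $C$, and that $C\subset\Int F_{i+1}$. A handle decomposition of $C\setminus\Int F_i$ relative to its boundary builds a regular neighbourhood of $F_i\cup C$ from $F_i$, using handles of index less than $i$. It thus suffices to prove the following statement for $0\le j<i$.
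\begin{itemize}
\item[$(*_j)$] If $G'$ is obtained from an admissible submanifold $G$ of codimension $0$ by attaching a $j$-handle inside $\Int F_{i+1}$, then $Y(G')\hookrightarrow Y(G)$ is a weak equivalence.
\end{itemize}

We use downward induction on $j$. Write the handle as $D^j\times D^{n-1-j}$. For a finite nonempty set $T\subset\Int D^{n-1-j}$, put $G_T=G\cup(D^j\times T)$. For a given flow, the points of $\partial_+N$ that are not free lie in finitely many submanifolds of dimension at most $n-1-i<n-1-j$, by (G2). Hence $D^j\times\{t\}$ is free for almost every $t$, and the open sets $Y(G_{\{t\}})$ cover $Y(G)$. Their finite intersections are the $Y(G_T)$. Since $Y(G')\hookrightarrow Y(G_{\{t\}})$ is a weak equivalence, Lemma~\ref{lem:nerve} reduces $(*_j)$ to showing that $Y(G_{T'})\hookrightarrow Y(G_T)$ is a weak equivalence for $T'=T\sqcup\{t'\}$.

Let $\gamma$ be a segment from $t'$ to a nearest point of $T$, and put $G''=G_{T'}\cup(D^j\times\gamma)$. Pushing along $\gamma$ moves $G''$ into any neighbourhood of $G_T$. So by Lemma~\ref{lem:isotopy}, the composite
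\[
Y(G'')\hookrightarrow Y(G_{T'})\hookrightarrow Y(G_T)
\]
is a weak equivalence. After passing to regular neighbourhoods, $G''$ is obtained from $G_{T'}$ by attaching a $(j+1)$-handle. The first map is therefore a weak equivalence, by $(*_{j+1})$ if $j+1<i$, and by Proposition~\ref{prop:key} with $G_0=G_T$ if $j+1=i$. Hence so is the second.

Finally, suppose that the indices are restricted to $[p,q]$ and that $i\ge p$. For $l\ge q$, every set is $l$-free, so adding $C$ to $F_l$ changes nothing. Adding $C$ to $F_l$ for $i\le l<q$ only requires plugs of indices $l$ and $l+1$, which lie in $[p,q]$. So the proof applies unchanged. \qed

\section{Rearrangement in families}\label{s:order}

In this section we prove Theorem~\ref{thmA}. We order a family from the bottom up, one thin slab at a time. In \S\ref{ss:slabs} we show that a thin slab imposes a marking of the kind covered by Theorem~\ref{thm:marking}, and in \S\ref{ss:proofA} we carry out the induction.

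\begin{thm}\label{thm:order}
Let $K$ be a finite complex and $K_0$ a subcomplex. Every map of pairs
\[
(K,K_0)\longrightarrow(\cG(W),\cG^{\ord}(W))
\]
is homotopic, as a map of pairs, to a map into $\cG^{\ord}(W)$. If all indices lie in $[p,q]$, they may be kept there throughout the homotopy.
\end{thm}

We denote the given family by $h_k$. We fix a metric $g$ and put $\Phi_k=(h_k,g)$. A flow is \emph{ordered up to $c$}, relative to the parameter $k$, if none of its retrograde orbits is contained in $\{h_k\le c\}$. By Lemma~\ref{lem:open}, this is an open condition on the flow and on $k$.

\subsection{Thin slabs}\label{ss:slabs}

\begin{lem}\label{lem:eps}
There is an $\epsilon>0$ with the following property. If an orbit of $\Phi_k$ joins two critical points whose values differ by at most $2\epsilon$, then it runs from a nondegenerate point of some index $j$ to a nondegenerate point of index $j+1$.
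\end{lem}
\begin{proof}
Otherwise, there is a sequence of counterexamples along which the difference of values tends to $0$. By (G3), a subsequence converges to a constant broken orbit. So the two ends converge to the same critical point, and (G1) gives a contradiction.
\end{proof}

\begin{prop}\label{prop:slab}
Fix $k\in K$ and $c\le c^+\le c+\epsilon$. Among the flows which agree with $\Phi_k$ near $\{h_k\ge c\}$, the inclusion of those ordered up to $c^+$ into those ordered up to $c$ is a weak equivalence.
\end{prop}
\begin{proof}
A family of such flows agrees with $\Phi_k$ near $\{h_k\ge c'\}$, for some regular value $c'$ with $c-\epsilon<c'<c$. So we may fix $c'$ and work with flows on $N=\{h_k\le c'\}$. Write $Y(\emptyset)$ for the space of all ordered flows on $N$. It suffices to show that, for $e\in\{c,c^+\}$, the flows ordered up to $e$ form a weakly equivalent subspace of $Y(\emptyset)$.

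By Lemma~\ref{lem:eps}, the slab $\{c'\le h_k\le e\}$ contains no retrograde orbit. Let $b$ be a critical point in the slab with $\ind(b)<n-1$; other critical points are never the end of a retrograde orbit. Put $i(b)=\max(1,\lfloor\ind(b)\rfloor)$, and let $C_b$ be the intersection of the descending set of $b$ with $\partial_+N$. A flow in $Y(\emptyset)$ is ordered up to $e$ if and only if each $C_b$ is $i(b)$-free. We impose these conditions one at a time.

We begin with the birth--death points $b$. By Lemma~\ref{lem:eps}, these are joined to no other critical point of the slab. So the $C_b$ are disjoint closed discs. By Lemma~\ref{lem:isotopy}, we may replace each of them by a point. Since $i(b)\ge1$, Theorem~\ref{thm:marking} shows that marking these points does not change the weak homotopy type.

We then take the nondegenerate points $b$ in order of increasing value. The set $C_b$ is a submanifold of dimension $\ind(b)-1<i(b)$. By (G3) and Lemma~\ref{lem:eps}, its closure adds only points of sets $C_{b'}$, where $b'$ is lower than $b$ and $i(b')\le i(b)$. These sets are already required to be $i(b)$-free, so we may include them in $F_{i(b)}$. Theorem~\ref{thm:marking} therefore applies to the closure of $C_b$.

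If the indices lie in $[p,q]$, then $i(b)\ge p$, so the restricted form of Theorem~\ref{thm:marking} applies in each step.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:order}}\label{ss:proofA}

Choose numbers $c_0<c_1<\dots<c_r$ in $(-1,n+1)$, with gaps at most $\epsilon$, such that all critical values of the $h_k$ lie between $c_0$ and $c_r$. By induction on $l$, we construct a family of flows $\Phi^l_k$ with three properties: it is homotopic to $\Phi_k$ relative to $K_0$, it agrees with $\Phi_k$ near $\{h_k\ge c_l\}$, and it is ordered up to $c_l$. We start with $\Phi^0=\Phi$.

Suppose that $\Phi^l$ has been constructed. Let $\vartheta\colon\bR\to[0,1]$ be a smooth function which is positive exactly on $(0,\infty)$, and put $\chi_k=\vartheta(c_l-h_k)$. Let $\mathcal V$ be the vector space of pairs consisting of a function and a symmetric $2$-tensor on $W$, both vanishing on a fixed thin collar of $\partial W$. We define open subsets $X^+\subset X\subset K\times\mathcal V$ by
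\begin{align*}
X&=\{(k,v)\mid \Phi^l_k+\chi_kv\text{ is a flow, ordered up to }c_l\},\\
X^+&=\{(k,v)\mid \Phi^l_k+\chi_kv\text{ is a flow, ordered up to }c_{l+1}\}.
\end{align*}
In the restricted case, we also require the indices to lie in $[p,q]$, which is an open condition.

We claim that the inclusion of fibres $X^+_k\subset X_k$ is a weak equivalence for every $k$. Since $\vartheta$ vanishes to infinite order at $0$, we can approximate $\chi_kv$ in the $C^\infty$ topology by cutting off $v$ near $\{h_k\ge c_l\}$, uniformly for $v$ in a compact set. So we may restrict to those $v$ which vanish near $\{h_k\ge c_l\}$. These correspond bijectively to the flows in Proposition~\ref{prop:slab}, which proves the claim.

Let $E$ be the space of pairs $(k,\gamma)$, where $\gamma$ is a path in $X_k$ from $0$ to a point of $X^+_k$. It is an open subset of the product of $K$ with the space of paths in $\mathcal V$ starting at $0$. The fibres of $E\to K$ are homotopy fibres of the inclusions $X^+_k\subset X_k$, so they are weakly contractible. Over $K_0$, the flow $\Phi^l_k=\Phi_k$ is ordered, so the constant paths define a section. By Lemma~\ref{lem:weiss}, this section extends to a section $k\mapsto\gamma_k$ over $K$. We set
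\[
\Phi^{l+1}_k=\Phi^l_k+\chi_k\gamma_k(1),
\]
which has the three required properties.

The flows $\Phi^r_k$ have no critical points in $\{h_k\ge c_r\}$, so they are ordered. Lemma~\ref{lem:values} now deforms their functions into $\cG^{\ord}(W)$. This deformation changes no index, and over $K_0$ it stays in $\cG^{\ord}(W)$. \qed

\section{Moduli spaces with tangential structures}\label{s:moduli}

In this section we prove Theorem~\ref{thmC}. We adapt the preceding arguments to framed functions in \S\ref{ss:framed}, and apply the result to manifold bundles in \S\ref{ss:proofC}.

\subsection{Framed functions}\label{ss:framed}

\begin{defn}
A \emph{framing} of a flow $(f,g)$ is a tuple of vector fields $v_1,\dots,v_n$ on $W$ satisfying the following conditions.
\begin{itemize}
\item At a critical point of index $j$ or $j+\half$, the vectors $v_1,\dots,v_j$ project orthogonally to a basis of the negative eigenspace of the Hessian.
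\item At a point of index $j+\half$, the vectors $v_1,\dots,v_{j+1}$ project to a basis of the nonpositive eigenspace. Modulo the first $j$ projections, the last one is a positive multiple of the null vector along which the third derivative of $f$ is positive.
\end{itemize}
We write $\cG^{\fr}(W)$ for the space of framed flows, and $\cG^{\fr,\ord}(W)$ for the subspace in which $f$ is ordered.
\end{defn}

These conditions are open. The usual definition \cite{Igu87,EM12} asks instead for orthonormal frames of the eigenspaces along the critical locus. Projection and the Gram--Schmidt process, applied first near the birth--death points, show that the two versions are weakly equivalent. The framed function theorem \cite{EM12}, \cite[Cor.~B]{Kup} states that $\cG^{\fr}(W)$ is weakly contractible.

\begin{thm}\label{thm:framed}
The space $\cG^{\fr,\ord}(W)$ is weakly contractible.
\end{thm}
\begin{proof}
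It suffices to prove the framed versions of Theorems~\ref{thm:marking} and~\ref{thm:order}. Apart from small perturbations, their proofs change a flow in only the following ways:
\begin{itemize}
\item by modifications supported away from the critical points;
\item by adding constants to $f$ near its critical points, or composing $f$ with an increasing diffeomorphism;
\item by inserting or deleting the plugs of Lemma~\ref{lem:plug}.
\end{itemize}
Small perturbations and the first two operations preserve framings. We frame the plug once and for all, by taking $v_1,\dots,v_{i+1}$ to be $\partial_{x_1},\dots,\partial_{x_i},\partial_z$ near its critical points. The vector fields are unconstrained away from critical points, so we can arrange this before the pair is created. In \S\ref{ss:proofA}, we enlarge $\mathcal V$ to include $n$-tuples of vector fields; the sets $X$ and $X^+$ remain open. With these conventions, the proofs apply as written.
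\end{proof}

\subsection{Proof of Theorem~\ref{thmC}}\label{ss:proofC}

Let $\theta\colon B\to\B\Orth(n)$ be a fibration, and let $\gamma_n$ be the tautological bundle. Let $\Bun^\theta(W)$ be the space of bundle maps $TW\to\theta^*\gamma_n$ with a prescribed restriction over $\partial W$. As in \cite[\S4.1]{LS}, we put $\B\Diff^\theta(W)=\Bun^\theta(W)_{h\Diff(W)}$.

\begin{coro}\label{cor:moduli}
For every smooth $W$-bundle over a CW complex, the space of fibrewise ordered framed functions is weakly contractible, also relative to a given one over a subcomplex. For every $\theta$, the forgetful map
\[
\bigl(\cG^{\fr,\ord}(W)\times\Bun^\theta(W)\bigr)_{h\Diff(W)}\longrightarrow\B\Diff^\theta(W)
\]
is a weak equivalence.
\end{coro}
\begin{proof}
Fibrewise ordered framed functions are the sections of an associated bundle with fibre $\cG^{\fr,\ord}(W)$. The displayed map is a bundle with the same fibre. Both statements thus follow from Theorem~\ref{thm:framed}.
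\end{proof}

\begin{rmk}
Let $f$ be a fibrewise ordered function, and let $1\le i\le n-2$. The level $f=i+\half$ cuts each fibre into two parts. It is smooth except at the birth--death points of index $i+\half$, where it has the form $z^3=|x|^2-|w|^2$. Crossing such a point in the base adds a trivial $i$-handle to the lower part, and a trivial $(n-1-i)$-handle to the upper part, or removes such a pair. For $n=3$ this is the stabilisation of a Heegaard splitting. For $n=4$, the levels $\frac32$ and $\frac52$ give the three-part decomposition described in the introduction.
\end{rmk}

\end{document}
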